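\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,fullpage}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{fact}[lemma]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\B}{\mathbb B}
\newcommand{\M}{\mathbb M}
\newcommand{\bU}{\mathbb U}
\newcommand{\hU}{\widehat{\mathbb U}}
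\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\hN}{\widehat{\mathcal N}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fF}{\mathfrak F}
\newcommand{\Jac}{\mathbf J}
\newcommand{\Ran}{\R_{\mathrm{an}}}
\newcommand{\Rae}{\R_{\mathrm{an},\exp}}
\newcommand{\inv}{^{\mathrm{inv}}}
\renewcommand{\preceq}{\preccurlyeq}
\renewcommand{\succeq}{\succcurlyeq}
\renewcommand{\epsilon}{\varepsilon}

\title{An o-minimal structure with an $H$-closed Hardy field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\D$ be the field of grid-based transseries which satisfy an ordinary differential equation definable in $\Ran$. We realize $\D$ as a field of analytic germs, and we show that these germs generate an o-minimal, model complete expansion of $\Rae$ whose Hardy field is exactly $\D$. Thus, there is an o-minimal structure whose Hardy field is $H$-closed: it has the intermediate value property for differential polynomials of every order, and it is elementarily equivalent to the differential field of transseries. It also follows that the formal power series solutions of singular analytic differential equations are all asymptotic expansions of solutions definable in a single o-minimal structure.
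\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\cR$ be an o-minimal expansion of the real field. The \textbf{Hardy field} $H(\cR)$ consists of the germs at $+\infty$ of the unary functions definable in $\cR$. It is an ordered differential field, closed under composition. Fornasiero and Kaplan~\cite{FK21} study derivations which are compatible with an o-minimal structure, and their two motivating examples are $H(\cR)$ and the field of transseries. The second example is existentially closed among $H$-fields. In this paper, we show that the first can be as well.

\medskip

A Hardy field or differential field of transseries $H\supseteq\R$ is \textbf{$H$-closed} if it is closed under integration and exponentiation, and every differential polynomial over $H$ which changes sign on an interval of $H$ has a zero in that interval. Aschenbrenner, van den Dries and van der Hoeven showed that such fields are existentially closed among $H$-fields, that they are all elementarily equivalent, and that they have no proper differentially algebraic $H$-field extension with the same constants~\cite{ADH17,ADH18}.

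\medskip

It is natural to ask which differential equations can be solved in a field $H(\cR)$; see for instance~\cite{MM17}. The field $H(\Rae)$ is not even closed under integration~\cite{DMM97}. Speissegger's Pfaffian closure~\cite{Sp99} takes care of first order equations. In higher order, the closest results concern power series. Van den Dries and Speissegger~\cite{DS00} treat series which are multisummable in the positive real direction. Rolin, Sanz and Sch\"afke~\cite{RSS07} treat single trajectories under hypotheses on the Stokes phenomenon, and they also construct a non-oscillating trajectory which lies in no o-minimal structure. On the other side, $H$-closed Hardy fields were constructed by van der Hoeven~\cite{Ho09}, all maximal Hardy fields are $H$-closed~\cite{ADH24}, and the whole field of transseries is isomorphic to an analytic Hardy field~\cite{AD23}. These constructions do not control composition, which is a prerequisite for o-minimality.

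\medskip

Let $\T$ be the field of grid-based transseries. Let $\D$ be the set of $f\in\T$ such that $f^{(n)}=\psi(f,f',\ldots,f^{(n-1)})$ for some $n$ and some function $\psi$ definable in $\Ran$. This is the $\delta$-closure of the empty set in the sense of~\cite[\S3]{FK21}. It contains every differentially algebraic transseries.

\begin{thm}\label{main}
There is a map $s$ from $\D$ to the ring of germs at $+\infty$ of real analytic functions with the following properties.
\begin{enumerate}[(1)]
\item The map $s$ is an embedding of ordered differential fields over $\R(x)$. It commutes with exponentiation, restricted analytic functions and composition.
\item The expansion $\R_\D$ of $\Rae$ by analytic representatives, on closed half-lines, of the germs in $s(\D)$ is o-minimal and model complete.
\item The Hardy field of $\R_\D$ is $s(\D)$, and it is $H$-closed.
\end{enumerate}
\end{thm}

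In \S\ref{sec:good}, we use compatible derivations to exhaust $\D$ by subfields which involve only finitely many scales of growth and which are closed under linearization. In \S\ref{sec:lifts} and \S\ref{sec:sum}, we sum these subfields one scale at a time. The idea that such a summation should exist is due to \'Ecalle~\cite{Ec92}, and so is the device of obtaining a real sum from the square root of the automorphism which compares two lateral sums. Functions defined up to exponentially small errors on nested domains were used by Ilyashenko~\cite{Il91} and by Malgrange and Ramis~\cite{MR92}, and the multisummability of power series solutions is a theorem of Braaksma~\cite{Br92}. We prove what we need directly.

\medskip

In \S\ref{sec:omin}, we prove o-minimality. The main point is that a relation between summed functions at several points which holds up to a flat error can be made to hold exactly. The error satisfies a linear differential equation, so it suffices to check this along one curve, and an induction provides a curve with coordinates in $\D$. The use of valuations here follows Wilkie~\cite{Wi96} and van den Dries, Macintyre and Marker~\cite{DMM94}. Appendix~\ref{sec:app} contains the fixed point argument needed in \S\ref{sec:sum}.

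\subsection{Notation and conventions}
Let $T$ and $T_e$ be the theories of $\Ran$ and $\Rae$, with constants for all real numbers. Unless we say otherwise, \emph{definable}, \emph{independent} and $\dcl$ refer to $T$. We write $\Jac_P$ for the Jacobian matrix of $P$, $f^\dagger$ for $f'/f$, $g\inv$ for a compositional inverse, and $\exp_p,\log_p$ for iterates. The letter $C$ denotes a real constant which may increase from line to line.

\begin{fact}[{\cite[2.15 and \S4]{DMM94}}]\label{dmm}
Every definable function is given piecewise by terms built from the field operations, roots and restricted analytic functions. The theory $T_e$ is model complete. If $K$ is a $T$-submodel of a model of $T_e$ and $K$ is closed under $\log$, then every $T$-embedding of $K$ into a model of $T_e$ which commutes with $\log$ preserves all $T_e$-formulas.
\end{fact}

\begin{fact}[{\cite[\S2 and \S4]{DL95}}]\label{sections}
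Let $\cO$ be a convex subring of a model of $T$. Every submodel contained in $\cO$ extends to a \textbf{section}, that is, a submodel contained in $\cO$ which maps onto the residue field. The residue map induces an isomorphism between any two sections. The same holds for $T_e$ if $\cO$ is the convex hull of a submodel.
\end{fact}

Our reference for $\T$ is~\cite{Ho06}. We use the usual relations $\preceq,\prec,\asymp,\sim$, also on $\T[i]$. A transseries is \textbf{purely large} if all of its monomials are $\succ1$; the monomials are the exponentials of the purely large transseries. The field $\T$ is a model of $T_e$, and its derivation obeys the chain rule for definable functions~\cite[Lemma 2.9]{FK21}.

\begin{fact}[{\cite[Chapters 5, 7 and 9]{Ho06}}]\label{trans}\
\begin{enumerate}[(1)]
\item $\T$ is $H$-closed, and it is closed under composition and compositional inversion.
\item Every linear differential system over $\T$ has a fundamental matrix which is invertible over the ring $\bigoplus_\kappa\T[i]e^{i\kappa}$, where $\kappa$ ranges over the purely large transseries. This ring has constants $\C$.
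\item If $\epsilon\prec g$ and $(\fm^\dagger\circ g)\epsilon\prec1$ for all $\fm\in\supp f$, then $f\circ(g+\epsilon)=\sum_n(f^{(n)}\circ g)\epsilon^n/n!$.
\end{enumerate}
\end{fact}

By~\cite[Corollary 3.8]{FK21}, every element of $\T$ which is differentially algebraic over $\D$ lies in $\D$. Thus, $\D$ is $H$-closed and it is a model of $T_e$. By the chain rule, $\D$ is closed under composition and inversion.

\begin{remark}\label{flat}
Let $\fF$ be a convex group of monomials. For $g\in\T$, let $g^\flat$ be the part of $g$ supported on $\fF$. The field of transseries supported on $\fF$ is a model of $T$ closed under $\log$, and it contains the exponential of one of its elements whenever the dominant monomial of that exponential is in $\fF$. Suppose that $g>\R$ and that $g$ and all $\fm\circ g$ with $\fm\in\supp f$ have their dominant monomials in $\fF$. Then Fact~\ref{trans}(3) expands $f\circ g$ around $g^\flat$, and induction on exponential height shows that $f\circ g^\flat$ is supported on $\fF$. Hence $(f\circ g)^\flat=f\circ g^\flat$.
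\end{remark}

\section{Good transseries}\label{sec:good}

In this section, we construct the subfields of $\D$ which are summed in \S\ref{sec:sum}.

\subsection{Frames}
A \textbf{frame} is a real vector space $W$ of purely large transseries with a basis of positive elements $\nu_1\prec\cdots\prec\nu_n$ such that $\nu_1=\log x$ and $\supp\nu_l\subseteq e^W$ for $l\geq2$. Let $\F_l$ be the field of transseries supported on $\exp(\R\nu_1+\cdots+\R\nu_l)$ and put $\F:=\F_n$. Each $\F_l$ is a differential field and a model of $T$, and $\nu_{l+1}\in\F_l$ for $l\geq1$. Each $f\in\F_l$ is a sum of \textbf{components} $f_\alpha\in\F_{l-1}e^{-\alpha\nu_l}$, with finitely many $\alpha\in\R$ below any bound. The least such $\alpha$ is the \textbf{$l$-order} of $f$. For $l\geq2$, differentiation acts componentwise. Given finitely many transseries, their compositions with $\exp_p$ for large $p$ lie in the field $\F$ of some frame~\cite[\S4.4]{Ho06}.

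\begin{fact}[{\cite[\S7.4]{Ho06}}]\label{surj}
For $l\geq1$, every nonzero linear differential operator over $\F_l$ is surjective on $\F_l[\log x]$.
\end{fact}

The same is then true over $\F_l[i]$, since a nonzero complex operator has a nonzero real right multiple. Fix a frame $W$ and put
\[
\B\ :=\ \bigoplus_{\kappa\in W}\F[i][\log x]\,e^{i\kappa}.
\]
This ring is closed under integration and contains $e^\lambda$ for $\lambda\in W_\C:=W+iW$. It is \textbf{simple}: it has no nontrivial differential ideals. This follows by the usual argument with an element of minimal length, since $1/x$ has no primitive in $\F[i]$ and $i\kappa'$ is not a logarithmic derivative there for $\kappa\neq0$. The same argument applies to the rings of this form over differential subfields of $\F$.

\medskip

Let $d:\F\to\Omega$ be the universal derivation which obeys the chain rule for definable functions. By~\cite[Lemmas 2.13 and 2.19]{FK21}, a tuple $y$ is independent if and only if $dy$ is linearly independent, and the rule $(f\,dg)':=f'dg+f\,d(g')$ defines a derivative on $\Omega$. Extend $d$ to a map $\B\to\B\otimes_\F\Omega$ by $d\log x:=dx/x$ and $de^{i\kappa}:=ie^{i\kappa}d\kappa$. A form $\omega\in\B\otimes\Omega$ is \textbf{horizontal} if $\omega'=0$. Let $\Omega^h$ be the $\B$-span of the horizontal forms.

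\begin{definition}
An element $b\in\B$ is \textbf{good} if $db\in\Omega^h$. Let $\E=\E_W$ be the set of good elements of $\F$, and let $V$ be the set of good elements of $W$.
\end{definition}

\begin{lemma}\label{basic}\
\begin{enumerate}[(1)]
\item The good elements form a differential ring, closed under conjugation. The set $\E$ is a model of $T$, and $x\in\E\subseteq\D$.
\item If $\omega'\in\Omega^h$, then $\omega\in\Omega^h$. Hence $b$ is good if $b'$ is good, or if $b$ is a unit and $b^\dagger$ is good.
\item For nonconstant $\mu\in\E$, the module $\Omega^h$ does not change if $d/dx$ is replaced by $d/d\mu$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $f\in\E$, then all $df^{(n)}$ lie in a finitely generated module, so $f\in\D$. The rest of (1) is immediate. For (2), if $\omega'=\sum b_k\omega_k$ with $\omega_k$ horizontal, then $\omega-\sum(\int b_k)\omega_k$ is horizontal. Apply this to $db$ and $db/b$. For (3), let $\Omega^0$ be the kernel of the $\B$-linear map $df\mapsto f'$. Rescaling the derivation rescales the derivative on $\Omega^0$, so the span $\Omega^{0,h}$ of the horizontal forms in $\Omega^0$ does not change. For the derivation $d/d\mu$, the horizontal forms span $\B d\mu+\Omega^{0,h}$. This equals $\B dx+\Omega^{0,h}$, as $d\mu-\mu'dx\in\Omega^{0,h}$.
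\end{proof}

\subsection{Closure properties}
Let $l\geq1$, let $\mu\in\E\cap\F_l$ be nonconstant, and use $d/d\mu$ as the derivation. A \textbf{system} in $\E\cap\F_l$ is an independent tuple $y$ from this field with $y'=P(y)$ for some definable map $P$. Every finite subset of $\E\cap\F_l$ lies in $\dcl(y)$ for some system $y$.

\begin{lemma}\label{fund}
For such a system, the equation $u'=\Jac_P(y)u$ has a fundamental matrix $Ye^\Lambda$ with good entries, where $Y$ is invertible over $\F_l[i][\log x]$ and $\Lambda$ is diagonal with entries $\lambda_a\in W_\C$ satisfying $\lambda_a'\in\F_l[i]$.
\end{lemma}
\begin{proof}
Put $A:=\Jac_P(y)$. Write $dy=B\omega$, where $\omega$ is a column of horizontal forms which are linearly independent over $\C$. They are independent over $\B$ by simplicity, so $B'=AB$. As $y$ is independent, the columns of $B$ span a full space of solutions.

We claim that each solution is a sum of solutions $ue^\lambda$ with $u$ over $\F_l[i][\log x]$. First separate the factors $e^{i\kappa}$. Now let $ue^\lambda$ be a nonzero solution with $u$ over $\F_m[i][\log x]$, where $m\geq l$. From $\lambda'u=Au-u'$, we get $\lambda'\in\F_m[i]$. If $m>l$, then the same equation shows that $\lambda'$ has nonnegative $m$-order. Since $\lambda$ is purely large, this gives $\lambda'\in\F_{m-1}[i]$. Each component of $u$ then gives a solution, so there are finitely many components, and we absorb their factors $e^{-\alpha\nu_m}$ into $e^\lambda$. The claim follows by descending induction on $m$.

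We may now take $B=Ye^\Lambda$ square. The element $\det Y$ generates a differential ideal of $\F_l[i][\log x]$, so it is a unit. Finally, $(B^{-1}dB)'=B^{-1}(dA)B$ has entries in $\Omega^h$, so $B$ has good entries by Lemma~\ref{basic}(2).
\end{proof}

\begin{lemma}\label{components}
Let $f\in\E\cap\F_l$. Then the components of $f$ and the purely large part of $f$ are good, and $\supp f\subseteq e^V$.
\end{lemma}
\begin{proof}
We use induction on $l$, the case $l=1$ being clear. Let $l\geq2$, and assume that $f$ is an entry of a system $y$ for $d/dx$. Let $\widehat\Omega$ be the $\F_l$-module of formal sums $\sum\eta_\alpha$, with finitely many $\alpha$ below any bound, where $e^{\alpha\nu_l}\eta_\alpha$ is in the $\F_{l-1}$-span of $d\F_{l-1}$. The map $\hat dg:=\sum dg_\alpha$ is a derivation $\F_l\to\widehat\Omega$ which commutes with differentiation. By Taylor expansion, it obeys the chain rule for restricted analytic functions, and hence for definable functions. Thus, the entries $\eta^a$ of $Y^{-1}\hat dy$ satisfy $(\eta^a)'=\lambda_a'\eta^a$. As above, either $\eta^a=0$ or $\lambda_a'\in\F_{l-1}[i]$. In both cases, each $e^{-\lambda_a}\eta^a_\alpha$ is a horizontal element of $\B\otimes\Omega$. Taking components in $\hat dy=Y\eta$ gives $df_\alpha\in\Omega^h$.

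Let $e^\lambda$ be the dominant monomial of a nonzero component $f_\alpha$. Then $\log|f_\alpha|\in\F_{l-1}+\R\log x$ is good, so its purely large part $\lambda$ is good by induction. The remaining claims follow by applying the induction hypothesis to $e^{-\lambda}f_\alpha$ and to $f_0$.
\end{proof}

Fix a basis $\log x=\mu_1\prec\cdots\prec\mu_r$ of $V$ consisting of positive elements, with $\mu_j\in\E$ for $j\geq2$. Put $\mu_{r+1}:=e^{\mu_r}$ and
\[
V_j\ :=\ \R\mu_1+\cdots+\R\mu_j,\qquad \E_j\ :=\ \{f\in\E:\supp f\subseteq e^{V_j}\},\qquad k_j\ :=\ \E_j[i][\log x].
\]

\begin{proposition}\label{structure}
We have $\E_0=\R$ and $\E_r=\E$. For $1\leq j\leq r$, the following hold.
\begin{enumerate}[(E1)]
\item $\E_j$ is a differential field and a model of $T$. It contains $e^{V_j}$ and $\mu_{j+1}$.
\item Each $f\in\E_j$ is a series $\sum c_\alpha e^{-\alpha\mu_j}$ with $c_\alpha\in\E_{j-1}$.
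\item For systems in $\E_j$, we may take $Y$ invertible over $k_j$ and $\lambda_a\in V_\C\cap k_j$ in Lemma~\ref{fund}.
\item For $\lambda\in V_\C\cap k_j$, the map $u\mapsto u'+\lambda'u$ is surjective on $k_j$.
\end{enumerate}
\end{proposition}
\begin{proof}
Each $\E_j$ has the form $\E\cap\F_l$, so Lemmas~\ref{basic} and~\ref{components} give everything up to (E2). Suppose that $\sum_pb_p(\log x)^pe^{i\kappa}$ is good, with $b_p\in\F[i]$. The automorphisms $\log x\mapsto\log x+c$ of $\B$ preserve goodness, so each $b_pe^{i\kappa}$ is good. If $b_p\neq0$, then $\log b_p+i\kappa$ is good, and $\kappa$ is the purely large part of its imaginary part. Hence $\kappa\in V$ and $b_p\in\E[i]$. This gives (E3), after moving a monomial from each column of $Y$ into $e^{\lambda_a}$. Together with Fact~\ref{surj} and Lemma~\ref{basic}(2), it also gives (E4).
\end{proof}

\begin{lemma}\label{exhaust}
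Let $A\subseteq\D$ be finite, let $W_1,\ldots,W_m$ be frames, and let $g_1,\ldots,g_m\in\D$ be positive and infinite. There are $p$ and a frame $W$ such that $\E_W$ contains $A\circ\exp_p$ and each $\E_{W_k}\circ g_k\circ\exp_p$.
\end{lemma}
\begin{proof}
We may assume that $A$ contains $x$ and the elements $\exp(\nu\circ g_k)$, for $\nu$ in the basis of $W_k$. Take an independent tuple $y$ with $A\subseteq\dcl(y)$ and $y'=P(y)$. Let $B$ be a fundamental matrix for $\Jac_P(y)$, as in Fact~\ref{trans}(2). Choose $p$ and $W$ such that after composition with $\exp_p$, the tuple $y$ lies in $\F$ and $B^{\pm1}$ have entries in $\B$. Then $\exp_px$ is good and $B^{-1}dy$ is horizontal for $d/d(\exp_px)$, so $y$ is good. Composition with $g_k\circ\exp_p$ maps the rings $\F$ and $\B$ of $W_k$ into those of $W$, and it maps $\Omega^{0,h}$ into $\Omega^{0,h}$. As it sends $x$ to a good element, it sends good elements to good elements.
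\end{proof}

\section{Lifts}\label{sec:lifts}

In this section, we fix a frame and we study realizations of $k_j$ up to errors which are smaller than every power of $e^{-\mu_{j+1}}$. We use the classical theorems of Phragm\'en and Lindel\"of; see~\cite[\S\S5.6--5.7]{Ti39}.

\subsection{Morphisms}
Put $\theta_n(w):=1/(\log w\cdots\log_nw)$ and $\theta:=\theta_r$. In estimates, $\theta_n$ stands for $\theta_n(|w|)$. A function is \textbf{negligible} if it is $o(\theta_n)$ for every $n$. For constant multiples $\alpha,\beta$ of functions $\theta_n$ with $n\geq1$, put
\[
U(\alpha,\beta)\ :=\ \{w:|w|\text{ is large and }-\pi/2+\alpha<\arg w<\pi/2+\beta\}.
\]
Germs and asymptotic statements on a domain refer to the points at large distance from its boundary. A holomorphic germ $F$ on $U(\alpha,\beta)$ is \textbf{slow} if it has a finite limit and $wF'(w)$ is negligible. In this case, $F(w)-F(|w|)$ is negligible.

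\medskip

We use two kinds of complete differential rings.
\begin{itemize}
\item Let $\phi$ be holomorphic on $U$, with $\phi'$ bounded and $\re\phi\to+\infty$. Let $\cN(U,\phi)$ be the ring of holomorphic germs on $U$ which are $O(e^{C\phi})$ for some $C$. Let $\hN(U,\phi)$ be its separated completion for the conditions $F=O(e^{-N\phi})$.
\item For $F$ holomorphic and of exponential type on a sector about the positive real axis, put $v(F):=\liminf_{w\to+\infty}-w^{-1}\log|F(w)|$. If $v(F)>c$, then $F=O(e^{-c|w|})$ on a narrower sector, so $v(F')\geq v(F)$. Let $\cA$ be the separated completion of the ring of these germs with respect to $v$.
\end{itemize}
An asymptotic statement about an element of a completion is a statement about all sufficiently good approximants; for $\cA$, it refers to some sector.

\begin{definition}
Let $\mu$ be $\log x$ or a positive infinite element of $\E_j$. A \textbf{morphism in the variable $\mu$} is a $\C$-algebra homomorphism $S$ from $k_j$ to one of these rings, or to the ring of complex-valued analytic germs at $+\infty$, such that:
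\begin{enumerate}[(i)]
\item $S\mu=w$ and $S(df/d\mu)=(Sf)'$;
\item $Sf=o(Sg)$ whenever $f\prec g$;
\item $S$ commutes with convergent power series at infinitesimal arguments from $\E_j$, and $S(e^\lambda)=\exp S\lambda$ for $\lambda\in V_j$.
\end{enumerate}
Put $(\bar Sf)(w):=\overline{(S\bar f)(\bar w)}$. We call $S$ \textbf{real} if $\bar S=S$.
\end{definition}

\begin{remark}\label{tube}
Let $\nu$ approximate $S\mu_j$, let $y$ be an independent tuple from $\E_j$, and let $\psi$ be definable. Near $y$, the function $\psi$ is given by a term. Induction on terms shows that, for some $C$, this term can be evaluated holomorphically on the tube $|\eta-(Sy)(w)|<|e^{-C\nu(w)}|$, that it is $O(e^{C\nu})$ there, and that $\psi(Sy)=S(\psi(y))$. If $S$ is real, then for large real $w$, the real approximants of $Sy$ lie in any given definable neighborhood of $y$. (Evaluate at an infinite point of an ultrapower and apply Fact~\ref{sections} to the convex ring generated by $e^\nu$.) Identities between definable functions near $y$ then persist on the tube.
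\end{remark}

We call $f\in k_j$ negligible if $f\prec\theta_n\circ\mu$ for every $n$. If $f\preceq1$, then $\mu\,df/d\mu$ is negligible, since $f\prec\log_{n+1}\mu$.

\begin{lemma}\label{dichotomy}
Let $S$ be a morphism in the variable $\mu\in\E_j$ and let $f\in k_j$. If $f$ is negligible, then so is $Sf$. Otherwise $\theta=o(Sf)$.
\end{lemma}
\begin{proof}
Put $l_0:=\mu$ and let $l_{k+1}\in V_j$ satisfy $e^{l_{k+1}}\asymp l_k$, until we reach $l_m\in\R\log x$. Then $1\leq m\leq r$ and $Sl_k\sim\log_kw$. If $fl_1\cdots l_{m-1}\prec1$, then $fl_1\cdots l_{m-1}\prec x^{-\epsilon}$ for some $\epsilon>0$, so $f$ and $Sf$ are negligible. Otherwise $f$ is not negligible and $\theta_{m-1}=O(Sf)$.
\end{proof}

The next lemma says that there is no ambiguity between consecutive scales.

\begin{lemma}\label{between}
Let $S_1,S_2$ be morphisms on $k_j$ in the variable $\mu_{j+1}$, with values in $\cA$ or in germs, and put $\nu:=\re S_2\mu_j$. Suppose that on the real axis, $S_1f$, $S_2f$ and $\bar S_2f$ agree up to $O(e^{-N\nu})$ for all $f$ and $N$. Then for each $f$ there is $\epsilon>0$ with $S_1f-S_2f=O(e^{-\epsilon w})$. If $j=r$ and the values are germs, then $S_1=S_2$.
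\end{lemma}
\begin{proof}
It suffices to consider a system $y$. Using good approximants, put $\delta:=(S_2Y)^{-1}(S_1y-S_2y)$ and $L_a:=S_2\lambda_a$. Then
\[
\delta_a'\ =\ L_a'\delta_a+g_a,\qquad |g|\ \leq\ e^{C\nu}|\delta|^2+e^{-w}.
\]
Put $m(w):=\sup_{t\geq w}\max_a|\delta_a(t)|$. Since $\re\lambda_a\in V$, either $\re L_a'\geq-C\nu'$ or $\re L_a'\leq-\epsilon<0$. In the first case, integration from $+\infty$ gives
\[
|\delta_a(w)|\ \leq\ \int_w^\infty e^{C\nu}|g|\ \leq\ o(1)m(w)+e^{-w/2}.
\]
In the second case, $|\delta_a(w)|\leq e^{-\epsilon}|\delta_a(w-1)|+\sup_{t\geq w-1}|g(t)|$. Thus, $m(w)\leq(e^{-\epsilon}+o(1))m(w-1)+e^{-w/2}$, and $m$ decays exponentially. If $j=r$, then only the first case occurs. For germs, the error $e^{-w}$ is absent, so $m=o(m)$ and $m=0$.
\end{proof}

\subsection{Stokes automorphisms}
For the rest of this section, fix $1\leq j<r$ and a positive $\mu\in\E_j$ with $\mu\asymp\mu_{j+1}$. Put $k:=k_j$ and let primes denote $d/d\mu$. We call $\lambda\in V_\C$ \textbf{nearly real} if $\lambda\preceq\mu$ and $\im\lambda/\mu$ is negligible. Let $\bU\subseteq\B$ be the ring generated over $k$ by the $e^\lambda$ with $\lambda$ nearly real. It is graded by the \textbf{weight} $\wt(fe^\lambda):=-\lim\lambda/\mu\in\R$. Let $\hU$ be its completion, and let $\wt(u)$ be the least weight occurring in $u$. By (E2), we have $k_{j+1}\subseteq\hU$. If $y$ is an independent tuple from $\E_j$ and $\wt(\tilde y-y)>0$, then we define $\psi(\tilde y)\in\hU$ by Taylor's formula for each definable $\psi$.

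\begin{lemma}\label{formal}
Let $y$ be a system in $\E_j$. If $\tilde y'=P(\tilde y)$ in $\hU$ and $\wt(\tilde y-y)>0$, then all weights of $\tilde y$ lie in a discrete monoid which depends only on $y$. If $\hU$ is embedded by composition in another ring of the same kind, then every such solution in the larger ring lies in $\hU$.
\end{lemma}
\begin{proof}
Take the monoid generated by the positive weights of the $e^{\lambda_a}$ with $\lambda_a$ nearly real. Let $Yu$ be the part of $\tilde y$ of weight $\alpha>0$. By induction on the weights which occur, $u_a'=\lambda_a'u_a+g_a$, where $g_a\in\bU$ has weight $\alpha$ and vanishes unless $\alpha$ is in the monoid. By (E4), this equation has a solution in $\bU$ of weight $\alpha$. Any other differs from it by a constant multiple of $e^{\lambda_a}$, which can be nonzero only if $\lambda_a$ is nearly real and $\wt(e^{\lambda_a})=\alpha$.
\end{proof}

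\begin{definition}
A \textbf{Stokes automorphism} is a differential $\C$-algebra endomorphism $\Phi$ of $\hU$ which fixes $\mu$ and satisfies
\[
\wt(\Phi u-u)>\wt(u),\qquad \Phi(\psi(y))=\psi(\Phi y),\qquad \Phi(e^\lambda)=e^\lambda\exp(\Phi\lambda-\lambda)
\]
for $u\neq0$, for $\psi$ and $y$ as above, and for nearly real $\lambda$. Put $\bar\Phi u:=\overline{\Phi\bar u}$.
\end{definition}

For $u\in\bU$, the weights of $(\Phi-1)^nu$ increase strictly, and by Lemma~\ref{formal} they lie in a fixed set with finitely many elements below any bound. Thus, $\Phi^t:=\sum_n\binom tn(\Phi-1)^n$ is defined for real $t$, and each homogeneous part of $\Phi^tu$ is polynomial in $t$. Polynomial identities which hold for natural $t$ hold for all $t$. Hence the $\Phi^t$ form a one-parameter group of Stokes automorphisms, and $\Phi^{1/2}$ is the unique Stokes automorphism with square $\Phi$.

\subsection{Comparing lifts}
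Two morphisms $k\to\cA$ in the variable $\mu$ are \textbf{congruent} if $v(S_1f-S_2f)>0$ for all $f$. A \textbf{lift} is such a morphism $S$ which is congruent to $\bar S$. A lift extends to $\hU$ by $S(e^\lambda):=\exp S\lambda$, and then
\begin{equation}\label{isometry}
v(Su)\ =\ \wt(u).
\end{equation}
Indeed, the ring of elements of pure weight $0$ is simple, and those with $v(Su)>0$ form a proper differential ideal. If $\Phi$ is a Stokes automorphism, then $S\Phi$ is a lift congruent to $S$.

\begin{definition}
A lift $S$ is \textbf{regular on $U$} if $Sf$ is a limit of slow germs on $U$ for each $f\preceq1$ in $k$. It is \textbf{upper} if it is regular on $U(a\theta,\theta_m)$ for some real $a>0$ and some $m\geq1$. A real lift $R$ is \textbf{balanced} if $R\Phi$ is upper for some Stokes automorphism $\Phi$ with $\bar\Phi=\Phi^{-1}$.
\end{definition}

Let $S$ be regular on $U$ and let $\lambda\preceq\mu$ be in $k$. Applying regularity to $\lambda/\mu$, we see that $S\lambda$ is a limit of germs $L$ on $U$ with
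\begin{equation}\label{reL}
\re L\ =\ \big(\lim\re\lambda/\mu+o(1)\big)\re w-\big(b(|w|)+\text{negligible}\big)\im w,
\end{equation}
where $b$ is the real part of $S(\im\lambda/\mu)$. Each element of $k$ has the form $fe^\lambda$ with $f\preceq1$ and $\lambda\in V_j$. Its image is therefore a limit of \textbf{tempered} germs on $U$, that is, germs $F$ with $\log|F|\leq o(|\re w|+\theta_n|w|)$ for every $n$.

\begin{proposition}\label{compare}
Let $S_1$ and $S_2$ be congruent lifts.
\begin{enumerate}[(1)]
\item If both are regular on $U=U(a\theta,-a\theta)$, where $a>0$, then $S_1=S_2\Delta$ for a Stokes automorphism $\Delta$.
\item If both are upper, then $S_1=S_2$.
\end{enumerate}
\end{proposition}
\begin{proof}
We begin with a scalar equation. Let $\lambda\in V_\C\cap k$, and let $\delta\in\cA$ be a limit of tempered germs on $U$ such that $v(\delta)>0$ and $g:=\delta'-S_2(\lambda')\delta$ satisfies $v(g)\geq\beta$. We claim that either $v(\delta)\geq\beta$, or $\lambda$ is nearly real and $v(\delta-cS_2e^\lambda)\geq\beta$ for some $c\in\C$. We work with approximants.

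Suppose that $\lambda\succ\mu$, so $S_2(\lambda')\to\infty$ on a sector. Let $M(\rho)$ be the maximum of $|\delta|$ on the disk of radius $\rho$ about a large real $w$, and fix a small $\eta>0$. For $\rho+1\leq\eta w$, Cauchy's estimate gives $M(\rho)\leq o(1)M(\rho+1)+\sup|g|$, where the supremum is over the disk of radius $\eta w$. Iterating this and then letting $\eta\to0$, we get $v(\delta)\geq\beta$.

Suppose that $\lambda\preceq\mu$ and $v(\delta)<\beta$. Integration along the real axis gives $c\neq0$ with $v(\delta-ce^L)\geq\beta$ and $0<v(e^L)<\beta$, where $L$ is as in \eqref{reL}. Thus, $\delta e^{-L}\to c$ on the real axis. If $\lambda$ is not nearly real, then $\theta=o(b)$ by Lemma~\ref{dichotomy}. On one of the curves $\arg w=\pm(\pi/2-2a\theta)$, we then have $\re L\geq\theta|w|$, so $\delta e^{-L}\to0$. Between this curve and the axis, $\delta e^{-L}$ has exponential type. It is therefore bounded there and its two limits agree, a contradiction. This proves the claim.

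Under the hypothesis of (2), suppose that $\delta$ is a limit of tempered germs on a common domain of regularity $U(a\theta,\theta_m)$. For nearly real $\lambda$, the same argument applies to the curve $\arg w=\pi/2+\theta_m/2$, where $\re L\geq v(e^L)\theta_m|w|/3$. So in this case, we always have $v(\delta)\geq\beta$.

\medskip

Now let $y$ be a system, and suppose that $\gamma:=v(S_1y-S_2y)$ is finite. The entries of $(S_2Y)^{-1}(S_1y-S_2y)$ satisfy scalar equations as above with $\beta=2\gamma$. In case (2), this gives $\gamma\geq2\gamma$, which is absurd. This proves (2).

For (1), suppose that we have $\tilde y$ over $\bU$ with $\wt(\tilde y-y)\geq\gamma$ and $v(S_1y-S_2\tilde y)\geq\beta\geq\gamma$. By \eqref{isometry}, we have $\wt(\tilde y'-P(\tilde y))\geq\beta$. Using (E3) and (E4), add terms of weight $\geq\beta$ to $\tilde y$ to arrange that this weight is $\geq\beta+\gamma$. The entries of $(S_2Y)^{-1}(S_1y-S_2\tilde y)$ are limits of tempered germs on $U$ by \eqref{reL}, and they satisfy scalar equations with errors of value $\geq\beta+\gamma$. By the claim, we can add constant multiples of columns of $Ye^\Lambda$ lying over $\bU$ to arrange that $v(S_1y-S_2\tilde y)\geq\beta+\gamma$. In the limit, we get $S_1y=S_2\tilde y$ with $\tilde y$ over $\hU$. By Remark~\ref{tube}, it follows that $S_1(\hU)\subseteq S_2(\hU)$. Take $\Delta:=S_2^{-1}S_1$.
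\end{proof}

\begin{corollary}\label{balancedunique}
Congruent balanced lifts are equal.
\end{corollary}
\begin{proof}
If $R_1\Phi_1$ and $R_2\Phi_2$ are upper, then they are the same lift $S$. Conjugation gives $\bar S=S\Phi_1^{-2}=S\Phi_2^{-2}$. Hence $\Phi_1=\Phi_2$ and $R_1=R_2$.
\end{proof}

Let $\tilde\mu\in\E_j$ be positive with $\tilde\mu\asymp\mu$. For a lift $S$ in the variable $\mu$, the element $S\tilde\mu$ is asymptotic to a positive multiple of $w$, so it has a compositional inverse in $\cA$. Then $\tilde Sf:=Sf\circ(S\tilde\mu)\inv$ is a lift in the variable $\tilde\mu$.

\begin{lemma}\label{variable}
If $R$ is balanced, then so is $\tilde R$.
\end{lemma}
\begin{proof}
If $S$ is upper, then $S\tilde\mu$ is a limit of germs $wF$, where $F$ is slow with positive limit and negligible imaginary part. In logarithmic coordinates, such a map has derivative $1+o(1)$ and changes arguments by a negligible amount. It has an inverse on any slightly smaller domain of the same kind, and composition with this inverse preserves slowness. Thus, $\tilde S$ is upper.

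For a Stokes automorphism $\Phi$, put
\[
\tilde\Phi u\ :=\ \sum_n\frac{(\tilde\mu-\Phi\tilde\mu)^n}{n!}\,\Phi\Big(\frac{d^nu}{d\tilde\mu^n}\Big).
\]
Taylor's formula gives $\widetilde{S\Phi}=\tilde S\tilde\Phi$ for every lift $S$. By \eqref{isometry}, $\tilde\Phi$ is a Stokes automorphism for $\tilde\mu$, and $\Phi\mapsto\tilde\Phi$ is a group homomorphism. It commutes with conjugation, and the lemma follows.
\end{proof}

\section{Summation}\label{sec:sum}

In this section, we prove part (1) of Theorem~\ref{main}.

\begin{definition}
A \textbf{summation} of $\E$ is a real germ-valued morphism $s$ on $k_r$ in the variable $x$ such that, for $1\leq j<r$, the map
\[
f\ \mapsto\ s(f)\circ s(\mu_{j+1})\inv\qquad(f\in k_j)
\]
agrees on the real axis with a balanced lift, up to $O(e^{-cw})$ for every $c$.
\end{definition}

We often use the following consequence of the mean value theorem. If two real germ-valued morphisms on $k_j$ agree up to every power of $e^{-\mu_l}$, where $l\geq j$, then they still do so after both are rewritten in another variable from $\E_j$.

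\begin{proposition}\label{unique}
There is at most one summation of $\E$.
\end{proposition}
\begin{proof}
Two summations agree on $\E_1$ up to every power of $e^{-\mu_1}=1/x$. Suppose that they agree on $\E_j$ up to every power of $e^{-\mu_j}$. If $j<r$, then their balanced lifts are congruent by Lemma~\ref{between}, and so equal by Corollary~\ref{balancedunique}. Thus, they agree up to every power of $e^{-\mu_{j+1}}$ on $\E_j$ and, by (E2), on $\E_{j+1}$. If $j=r$, then they are equal by Lemma~\ref{between}.
\end{proof}

\subsection{Existence}
Put $U_0:=U(4\theta,-4\theta)$ and $U_1:=U(-2\theta,2\theta)$. We first show that a little less than a half-plane at one scale contains a little more than a half-plane at the next.

\begin{lemma}\label{change}
Let $\sigma_j:k_j\to\hN(U_0,w)$ be a real morphism in the variable $\mu_j$. Then there is a holomorphic germ $\phi:U_1\to U_0$ with $\phi'\to0$ such that $\sigma f:=\sigma_jf\circ(\sigma_j\mu_{j+1})\inv$ defines a real morphism $\sigma:k_j\to\hN(U_1,\phi)$ in the variable $\mu_{j+1}$. We can take $\phi$ to be an arbitrarily good real approximant of $\sigma\mu_j$.
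\end{lemma}
\begin{proof}
Let $M$ be a good real approximant of $\sigma_j\mu_{j+1}$. Write $d\log\mu_{j+1}/d\log\mu_j=1+h$. Then $h$ is positive, and it is not negligible in the variable $\mu_j$, since $\log(\mu_{j+1}/\mu_j)$ exceeds some iterated logarithm of $\mu_j$. We claim that
\[
|M(\zeta)/\zeta M'(\zeta)|\ \leq\ 1-10\,\theta(|\zeta|)
\]
on $U_0$. This is clear if $h\succeq1$. If $h\prec1$, then $j\geq2$, and Lemma~\ref{dichotomy} shows that $\sigma_jh$ is slow and that $\theta=o(\sigma_jh)$. The claim follows.

Let $\phi$ be the inverse of $M$ on the real axis, and continue it along the arcs $w=\rho e^{it}$. As long as $\phi$ stays in $U_0$, we have $|d\log\phi/dt|\leq1-10\theta(|\phi|)$. In particular, $|\phi|$ stays within a bounded factor of $\phi(\rho)\leq\rho$. For $|t|\leq\pi/2+2\theta(\rho)$, this gives $|\arg\phi|\leq\pi/2-10\theta(|\phi|)$. Thus, $\phi$ continues to all of $U_1$. Put $\sigma^0f:=\sigma_jf\circ\phi$. Then $w-\sigma^0\mu_{j+1}$ is $O(e^{-N\phi})$ for a large $N$, and the composition in the statement is given by the convergent Taylor series
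\[
\sigma f\ =\ \sum_n\frac{(w-\sigma^0\mu_{j+1})^n}{n!}\,\sigma^0\Big(\frac{d^nf}{d\mu_{j+1}^n}\Big).\qedhere
\]
\end{proof}

We now tilt the half-plane upwards. Introduce a coordinate $z$ by $w=z(1+i\theta(z))$, and let $\Pi$ be the image of a half-plane $\re z>\rho$. As germs, $U(2\theta,\theta/2)\subseteq\Pi\subseteq U_1$. Put $\cN:=\cN(\Pi,\phi)$. Given a system $y$ in $\E_j$ for $d/d\mu_{j+1}$, a \textbf{$(c,N)$-solution} is a tuple $F$ from $\cN$ such that
\[
F-\sigma y\ =\ O(e^{-N\phi}),\qquad F'\ \equiv\ P(F)\mod e^{-cz}\cN.
\]
The following is proved in Appendix~\ref{sec:app}.

\begin{proposition}\label{solve}
Let $c>0$. For all sufficiently large $N$, there is a $(c,N)$-solution, and it is unique modulo $e^{-cz}\cN$. If $j=r$, then the same holds with the zero ideal in place of $e^{-cz}\cN$.
\end{proposition}

\begin{proposition}\label{exists}
There is a summation of $\E$.
\end{proposition}
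\begin{proof}
We construct real morphisms $\sigma_j:k_j\to\hN(U_0,w)$ in the variables $\mu_j$. Let $\sigma_1$ be the substitution $x\mapsto e^w$. Given $\sigma_j$, take $\phi$ and $\sigma$ from Lemma~\ref{change}, and suppose first that $j<r$.

For $f=\psi(y)\in\E_j$, let $S_cf$ be the class of $\psi(F)$ modulo $e^{-cz}\cN$, where $F$ is a $(c,N)$-solution with $N$ large. If $\chi(y)$ is another system, then $\chi(F)$ is a $(c,N-C)$-solution for it by Remark~\ref{tube}. Thus, uniqueness shows that $S_c$ is a well-defined differential homomorphism, that it commutes with convergent power series, that $S_c\mu_{j+1}=w$, and that the $S_c$ are compatible. Put $S_c\log x:=\log S_cx$, using the branch near $\sigma\log x$. For $\lambda\in V_j$, the quotient of $S_ce^\lambda$ by $\exp S_c\lambda$ has a representative which tends to $1$ and has logarithmic derivative in $e^{-cz}\cN$. Integration along horizontal rays shows that its class is $1$.

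Letting $c\to\infty$, we get a morphism $S:k_j\to\cA$. It is a lift by Lemma~\ref{between}. For $f\preceq1$, the approximants of $\sigma f$ are slow by Lemma~\ref{dichotomy}, so $S$ is regular on $U(2\theta,\theta/2)$. In particular, $S$ is upper. Proposition~\ref{compare} gives $S=\bar S\Delta$, and conjugation gives $\bar\Delta=\Delta^{-1}$. Therefore,
\[
R\ :=\ S\Delta^{-1/2}\ =\ \bar S\Delta^{1/2}
\]
is real and balanced.

On $U_2:=U(2\theta,-2\theta)$, we have $\re z\geq\frac13\re w$ and $\re\phi=o(\re w)$. Hence the $S_c$ also converge in $\hN(U_2,w)$. By \eqref{reL}, their limit extends to $\hU$, and it sends elements of weight $\alpha$ to elements which are $O(e^{(\epsilon-\alpha)w})$ for each $\epsilon>0$. Let $\sigma_{j+1}$ be the restriction of $S\Delta^{-1/2}$ to $k_{j+1}$, computed in this ring. If $f$ has leading part $c_\alpha e^{-\alpha\mu_{j+1}}$, then $\sigma_{j+1}f\sim(\sigma c_\alpha)e^{-\alpha w}$. It follows that $\sigma_{j+1}$ is a morphism.

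We check that it is real on $U_0$. The difference $\sigma_{j+1}f-\bar\sigma_{j+1}f$ vanishes in $\cA$. After multiplication by a fixed power of $e^{-w}$, it has approximants $G_c$ which are bounded on $U_2$ and $O(e^{-cw})$ on the real axis. Put $z_*:=w(1+3i\theta(w))$. The function $e^{cz_*}G_c$ is bounded on the axis and on the upper curve $\re z_*=0$, so it is bounded between them. On the upper half of $U_0$, we have $\re z_*\geq\frac15\re w$, so $G_c=O(e^{-cw/5})$. The lower half is symmetric. Thus, the difference vanishes in $\hN(U_0,w)$.

\medskip

For $j=r$, the same construction gives a germ-valued morphism $S$, which is real by Lemma~\ref{between}. Put $s(f):=Sf\circ(Sx)\inv$. At each stage, the new morphism agrees with $\sigma$ on $k_j$ along the real axis, up to every power of $e^{-\phi}$. By descending induction on $j$, the germ $s(f)\circ s(\mu_j)\inv$ agrees with $\sigma_jf$ up to every power of $e^{-w}$, for all $f\in k_j$. Since $\sigma_{j+1}$ induces the balanced lift $R$ on $k_j$, the map $s$ is a summation.
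\end{proof}

\subsection{Composition}
Let $s_W$ denote the summation of $\E_W$.

\begin{proposition}\label{natural}
Let $W$ and $W^*$ be frames and suppose that $\E_W\circ g\subseteq\E_{W^*}$. Then $s_{W^*}(f\circ g)=s_W(f)\circ s_{W^*}(g)$ for all $f\in\E_W$.
\end{proposition}
\begin{proof}
We mark objects attached to $W^*$ with a star. The map $\tilde s(f):=s^*(f\circ g)\circ s^*(g)\inv$ is a real morphism. By Proposition~\ref{unique}, it suffices to show that it is a summation. Fix $1\leq j<r$ and put $\mu:=\mu_{j+1}$. As $e^{\mu\circ g}\in\E^*$, we have $\mu\circ g\asymp\mu^*_{l+1}$ for some $l\geq1$. Note also that $r^*\geq r$.

Apply Remark~\ref{flat} to the group of monomials $\fm$ with $\log\fm\prec\mu\circ g$. The map
\[
\iota f\ :=\ f\circ g^\flat\ =\ (f\circ g)^\flat
\]
sends $k_j$ into $k^*_l$ by (E2). It extends to an embedding $\hU\to\hU^*$, where we use the variable $\iota\mu$ on the right. By Lemma~\ref{variable}, the summation $s^*$ induces a balanced lift $R$ of $k_l^*$ in this variable. Let $\Phi$ witness this. By Lemma~\ref{formal}, $\Phi$ preserves $\iota\hU$, so $R\iota$ is a balanced lift of $k_j$. It is induced by the morphism $s^\flat(f):=s^*(f\circ g^\flat)\circ s^*(g^\flat)\inv$.

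It remains to compare $\tilde s$ and $s^\flat$. Put $\epsilon:=g-g^\flat$, so $\epsilon\preceq e^{-\alpha\mu\circ g}$ for some $\alpha>0$. By the formal and the real Taylor formulas, both $\tilde s(f)\circ s^*(g)$ and $s^\flat(f)\circ s^*(g)$ have the asymptotic expansion $\sum_ns^*(f^{(n)}\circ g^\flat)s^*(\epsilon)^n/n!$. So $\tilde s$ and $s^\flat$ agree on $k_j$ up to every power of $e^{-\mu}$, and $\tilde s$ also induces $R\iota$.
\end{proof}

For $f\in\D$, choose $p$ and $W$ with $f\circ\exp_p\in\E_W$, and put
\[
s(f)\ :=\ s_W(f\circ\exp_p)\circ\log_p.
\]
Each summation commutes with $\log$. By Lemma~\ref{exhaust} and Proposition~\ref{natural}, the map $s$ is well-defined and has the properties in part (1) of Theorem~\ref{main}.

\section{O-minimality}\label{sec:omin}

From now on, we write $f$ for $s(f)$. Equip $\R$ with predicates for all subsets of all $\R^n$. Take a proper elementary extension ${}^*\R$, and let $(\M,M)$ be a sufficiently saturated elementary extension of the pair $({}^*\R,\R)$. Then $M$ is an elementary substructure of $\M$, it is bounded in $\M$, and each element $a$ of its convex hull has a standard part $\st a\in M$. All real sets and functions extend to $\M$, and \emph{path} means internal continuous path. By evaluating germs at a fixed positive infinite point, we view $\D$ as a $T_e$-submodel of $\M$. Since $s$ respects composition, we have
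\[
f(a)\ =\ f\circ a\in\D\qquad\text{for }f\in\D\text{ and positive infinite }a\in\D.
\]

\subsection{Marked sets}
A \textbf{mark of height $j\geq1$} is a system $y$ for $d/dx$ in the field $\E_j$ of some frame, with $e^{\mu_j}$ among its entries. We represent it by an analytic map on a closed half-line, and we put $\epsilon_y:=e^{-\mu_j}$. We also regard $(x,\log x)$ as a mark of height $0$, with $\epsilon_y:=1/x$, $P(y)=(1,1/y_1)$, $Y=\left(\begin{smallmatrix}1&0\\1/x&1\end{smallmatrix}\right)$ and $\Lambda=0$.

\begin{lemma}\label{flow}
For each mark $y$, there are $C$ and a definable map $\Fl$ such that $y(a+\tau)=\Fl(y(a),\tau)$ for all large $a$ and all $|\tau|\leq\epsilon_y(a)^C$.
\end{lemma}
\begin{proof}
Put $\epsilon:=\epsilon_y$. By induction on terms, for large $n$ we have $P(y+\epsilon^n\eta)=\epsilon^{-n}G(q,\eta)$ for $|\eta|\leq1$, where $q$ is a tuple of infinitesimals from $\dcl(y)$ and $G$ is restricted analytic. This identity holds at $y(a)$ for all large $a$. After time is rescaled by $\epsilon^{2n+1}$, the differential equation becomes $\dot\eta=\epsilon G(q,\eta)$. Its solution with $\eta(0)=0$ is analytic in $\epsilon$, $q$ and time, for small $\epsilon,q$ and time in $[-1,1]$.
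\end{proof}

A \textbf{marked set} is a set of the form
\[
Z\ =\ \big\{q\in\R^n:\big(q,y_1(a_1),\ldots,y_m(a_m)\big)\in D\big\},
\]
where the $y_i$ are marks, the $a_i$ are among the coordinates of $q$, and $D$ is definable in $\Rae$. The \textbf{height} of this presentation is the sum of the heights of the marks. We call projections of marked sets \textbf{existential}. The existential sets are closed under finite unions, intersections and products. By Lemma~\ref{exhaust}, they include the graphs of the functions in Theorem~\ref{main}(2).

Given a coordinate $h$ and a tuple of coordinates $c$ on $Z$, let $\lim Z$ be the set of limits of $c(q_n)$, for sequences $q_n\in Z$ with $h(q_n)\to+\infty$. Our goal is the following.

\begin{proposition}\label{curves}
Let $Z$ be a marked set.
\begin{enumerate}[(1)]
\item Each $p\in Z(\M)$ with $h(p)>\R$ is joined by a path in $Z(\M)$ to a point $q$ over $\D$ with $h(q)>\R$.
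\item The set $\lim Z$ is existential.
\end{enumerate}
\end{proposition}

We use induction on the height. For height $0$, both parts follow from the o-minimality of $\Rae$. In the next two subsections, we fix a height $\mathfrak h\geq1$ and assume the proposition for smaller heights.

\subsection{Correcting approximate solutions}
For a positive infinitesimal $t\in\M$, let $\cO_t$ be the convex ring generated by $1/t$, and let $\fm_t$ be its maximal ideal. Consider marks $y_1,\ldots,y_m$ of total height $\mathfrak h$, where $y_1$ has positive height. We work in a space with distinguished coordinates $t$ and $a_i$ and tuples of coordinates $w_i$, and we put
\[
\Psi\ :=\ \big(w_i-y_i(a_i)\big)_{i\leq m}.
\]

\begin{lemma}\label{correct}
Let $p$ be a point over $\M$ at which $t$ is a positive infinitesimal, each $a_i$ is positive and infinite, and
\[
\epsilon_{y_1}(a_1)\leq2t,\qquad\dcl(p)\subseteq\cO_t,\qquad\Psi\equiv0\mod\fm_t.
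\]
Let $D$ be a definable set containing $p$. Then there are a marked set $Z_1\subseteq D$ of height $<\mathfrak h$ containing $p$ and a continuous map $\pi:Z_1\to D\cap\{\Psi=0\}$ such that $|\pi q-q|\leq\min(t,t^{-C}|\Psi|)$ at each $q\in Z_1$, and such that $\pi$ sends points over $\D$ to points over $\D$.
\end{lemma}
\begin{proof}
Let $X\subseteq D$ be a definable analytic cell of least dimension containing $p$. By shrinking $X$, we can arrange that any given definable function is analytic on $X$ and bounded there by a power of $1/t$. Consider the column of definable $1$-forms
\[
\omega\ :=\ \big(dw_i-P_i(w_i)\,da_i\big)_{i\leq m}
\]
on $X$. We may assume that it has constant rank. Choose a maximal independent subfamily $\omega_I$ and coordinates $(u,v)$ on $X$ such that the square matrix $\omega_I(\partial_v)$ is invertible. Let $\ell$ be the matrix with $\ell\omega=0$ whose columns outside $I$ form the identity. Its rows span all relations among the entries of $\omega$. Note that
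\begin{equation}\label{dPsi}
d\Psi\ =\ \omega+\big((P_i(w_i)-P_i(y_i(a_i)))\,da_i\big)_{i\leq m}.
\end{equation}

\emph{Construction of $Z_1$ and $\pi$.} Let $X'\ni p$ be a definable subset of $X$ such that around each of its points, the coordinate ball of radius $t^C$ lies in $X$, the function $t$ varies by at most a factor $2$ on this ball, and the definable data above are bounded there by $t^{-C}$, together with their derivatives of order at most $2$. These data include the coordinate functions and the inverse of $\omega_I(\partial_v)$.

For each exponent $\lambda$ in the matrix $\Lambda$ of a mark $y_i$, let $\lambda^\circ$ be the dominant term of $\re\lambda$ (or $0$), and consider the ratio $|\lambda^\circ(a_i)/\log t|$. Increase $C$ so that those ratios which are finite at $p$ are at most $C$ there. Let $h$ be the minimum of the other ratios, $1/t$, and the $a_i$. Then $h(p)>\R$.

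Let $N$ be large; the exponents $C$ below do not depend on $N$. Let $j$ be the height of $y_1$. Let $y_1^*$ be the finite sum of the terms $c_\alpha e^{-\alpha\mu_j}$ of $y_1$ with $\alpha\leq N+1$, and put $y_i^*:=y_i$ for $i>1$. Let $Z_1$ be the set of points of $X'$ at which
\[
\epsilon_{y_1}(a_1)\leq2t,\qquad |w_i-y_i^*(a_i)|\leq t^N,\qquad h\geq h_0,
\]
and the ratios of the first kind are at most $C$. Here $h_0$ is a large real number. The functions $y_1^*$, $\epsilon_{y_1}$ and the $\lambda^\circ$ belonging to $y_1$ are obtained from finitely many elements of $\E_{j-1}$ and $x$ by functions definable in $\Rae$. So $Z_1$ is a marked set of height $<\mathfrak h$. It contains $p$, and on it we have $|\Psi|\leq2t^N$ and $\epsilon_{y_i}(a_i)\geq t^C$.

By \eqref{dPsi}, at points of $Z_1$ the matrix $\partial_v\Psi_I$ has an inverse bounded by $t^{-C}$. The second derivatives of $\Psi$ are bounded by $t^{-C}$ on the surrounding balls of radius $t^C$. By the implicit function theorem, each $q\in Z_1$ has a unique point $\pi q\in X$ within distance $t^{N/2}$ which has the same coordinates $u$ and satisfies $\Psi_I=0$. Near $\pi q$, the set $X_0:=\{\Psi_I=0\}$ is a graph over a ball of radius $t^C$ in $u$. The map $\pi$ is continuous and satisfies the required bound. By Lemma~\ref{flow}, $\pi q$ is definable over $q$ and the $y_i(a_i)$, so $\pi$ preserves points over $\D$.

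\medskip

It remains to show that $\Psi\circ\pi=0$ if $h_0$ is large. By saturation, it suffices to show this at the points of $Z_1(\M)$ where $h$ is infinite. Put $\eta:=\ell\Psi$. On $X_0$, this is the tuple of entries of $\Psi$ outside $I$, and $d\eta=\ell\,d\Psi$. By \eqref{dPsi}, $\eta$ satisfies a homogeneous linear differential equation along each smooth path in $X_0$ near $\pi(Z_1)$. Thus, \emph{the condition $\Psi=0$ is open and closed on this part of $X_0$}. We add $h$ as a coordinate and apply Proposition~\ref{curves}(1) to $Z_1$. This reduces the claim to a point $q\in\pi(Z_1)$ over $\D$ at which $h$ is infinite.

\medskip

\emph{The error is flat.} We compute at $q$ in $\D[i]$, with the derivation $d/d\log t$. The tangent vector $q'$ is $O(t^{-C})$. Write $q'=\xi+e$, where $\omega(\xi)=0$ and $e$ is a combination of the $\partial_v$. As $\Psi_I=0$, equation \eqref{dPsi} gives $e=O(t^{-C}|\Psi|)$. Let $A$ be block diagonal with blocks $a_i'\Jac_{P_i}(y_i(a_i))$. Then
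\[
\Psi'\ =\ \omega(e)+A\Psi+O(t^{-C}|\Psi|^2).
\]
Contracting the exterior derivative of the $i$th block $\omega_i$ of $\omega$ with $\xi$ gives $\xi(a_i)\Jac_{P_i}(w_i)\omega_i$. Apply this to the identity $\ell\omega=0$. Since the rows of $\ell$ span all relations, we get a matrix $B=O(t^{-C})$ such that $\ell'+\ell A=B\ell+O(t^{-C}|\Psi|)$. Hence
\[
\eta'\ =\ B\eta+O(t^{-C}|\Psi|^2).
\]
Let $Y$ and $\Lambda$ be block diagonal, with the matrices of the marks evaluated at the $a_i$ as blocks. Then $Y^{\pm1}=O(t^{-C})$ and $Y'+Y\Lambda'=AY$, so
\[
(\ell Y)'+\ell Y\Lambda'\ =\ B\ell Y+O(t^{-C}|\Psi|).
\]
By the Cauchy--Binet formula, some square matrix $G$ formed from columns of $\ell Y$ has $G^{-1}=O(t^{-C})$. Put $\zeta:=G^{-1}\eta$. Each entry satisfies
\[
\zeta_b'\ =\ \big(\lambda(a_i)\big)'\zeta_b+O(t^{-C}|\zeta|^2)
\]
for an exponent $\lambda$ of one of the marks $y_i$. Suppose that $\zeta\neq0$ and that $\zeta_b$ is its largest entry. Dividing by $\zeta_b$ and integrating, we get $\log|\zeta_b|=\re\lambda(a_i)+O(1)$. Since $|\zeta_b|\leq t^{N-C}$, the ratio attached to $\lambda$ cannot be of the first kind. It is therefore infinite at $q$. In any case, $\Psi(q)\prec t^n$ for every $n$.

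\medskip

\emph{The error is zero.} Apply Remark~\ref{flat} to the group $\fF$ of monomials lying between two powers of $t$. The point $q^\flat$ is over $\D$ by Lemma~\ref{exhaust} and (E2). It lies in $X$: the point of $X$ with coordinates $(u^\flat,v^\flat)$ is supported on $\fF$, and it is congruent to $q$ modulo $\fm_t$. Moreover, $\Psi(q^\flat)=\Psi(q)^\flat=0$. The points $q$ and $q^\flat$ lie on the same local graph in $X_0$, so $\Psi(q)=0$.
\end{proof}

\begin{corollary}\label{exact}
Let $a_1,\ldots,a_m\in\M$ be positive and infinite. Suppose that $t:=\epsilon_{y_1}(a_1)$ is the least of the $\epsilon_{y_i}(a_i)$, and let $b$ be a finite tuple from $\cO_t$. Then there is a $T$-submodel $K\subseteq\cO_t$, closed under $\log$, which contains elements $a_i^+\equiv a_i$ and $b^+\equiv b$ modulo $\fm_t$, as well as the entries of each $y_i(a_i^+)$.
\end{corollary}
\begin{proof}
Take a section of $\cO_t$, and write $\tilde u$ for its element congruent to $u\in\cO_t$. Let $K_0$ be the least submodel of the section which contains $\tilde b$, the $\tilde a_i$ and the $\tilde w_i$, where $w_i:=y_i(a_i)$, and which is closed under $u\mapsto\widetilde{\log u}$. We look for a $T$-embedding $\iota:K_0\to\M$ such that
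\[
\iota u\equiv u\mod\fm_t,\qquad\iota\tilde w_i=y_i(\iota\tilde a_i),\qquad\iota(\widetilde{\log u})=\log\iota u\quad\text{for }u>\R.
\]
These conditions form a small partial type. Each finite part is realized by a point $\pi p$ from Lemma~\ref{correct}, where $p$ is a tuple from $K_0$ and the logarithms are treated as additional marks of height $0$. So $\iota$ exists, and we take $K:=\iota K_0$.
\end{proof}

\subsection{The induction step}

\begin{proof}[Proof of Proposition~\ref{curves}]
Let $Z$ have height $\mathfrak h$. We absorb marks of height $0$ into $D$. For (2), it suffices by the saturation of $M$ to show that each $c_0\in(\lim Z)(M)$ lies in an existential subset of $\lim Z$. Given $c_0$, take $p\in Z(\M)$ with $h(p)>M$ and $\st c(p)=c_0$. So in both parts, we have a point $p\in Z(\M)$ with $h(p)>\R$.

If some $a_i$ is finite at $p$, then we restrict $a_i$ to a compact interval, on which $y_i$ is definable, and we apply the induction hypothesis. Assume that all $a_i$ are infinite, and that $t:=\epsilon_{y_1}(a_1)$ is the least of the $\epsilon_{y_i}(a_i)$. Apply Corollary~\ref{exact} to $b:=(t,\min(h,1/t),c)$, where we omit $c$ unless we are proving (2) and $1/t>M$. We get a tuple
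\[
p^+\ =\ \big(t^+,h^+,c^+,(a_i^+,w_i^+)_{i\leq m}\big)
\]
from $K$ with $w_i^+=y_i(a_i^+)$. Choose a cell $D_2$, definable in $\Rae$ and containing $(p^+,p)$, such that at each $(q^+,q)\in D_2$, the pairs $(w_i^+,a_i-a_i^+)$ and the numbers $a_i^+$ satisfy the bounds of Lemma~\ref{flow}, and
\[
\big(q,\Fl_i(w_i^+,a_i-a_i^+)_{i\leq m}\big)\in D,\qquad h\geq h^+-1,\qquad|c-c^+|\leq t^+.
\]
Then
\begin{equation}\label{backtoZ}
(q^+,q)\in D_2\text{ and }w_i^+=y_i(a_i^+)\text{ for all }i\quad\Longrightarrow\quad q\in Z.
\end{equation}
Let $D_1$ be the projection of $D_2$ to the coordinates $q^+$. By Fact~\ref{dmm} and compactness, the statement $p^+\in D_1$ follows from finitely many $T$-formulas and equations $w=\log a$ with $a>\R$ which hold in $K$. Extend $p^+$ to a tuple $\hat p$ from $K$ containing the elements involved, and treat these equations as marks of height $0$. We get a definable set $\hat D\ni\hat p$ such that $\hat D\cap\{\Psi=0\}$ projects into $D_1$. We may assume that $t^+h^+\leq2$ on $\hat D$. Take $Z_1$ and $\pi$ from Lemma~\ref{correct} for $\hat p$ and $\hat D$. Note that $\pi\hat p=\hat p$.

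\medskip

For (1), the induction hypothesis joins $\hat p$ in $Z_1$ to a point over $\D$ at which $h^+$ is infinite. Apply $\pi$ and project to $D_1$. As $D_2$ is definably homeomorphic over $D_1$ to the product of $D_1$ and an open cube, the resulting path lifts to a path in $D_2$ from $(p^+,p)$ to a point over $\D$. By \eqref{backtoZ}, this gives the required path in $Z$.

\medskip

For (2), suppose first that $1/t>M$. Form $\lim Z_1$ using the coordinates $h^+$ and $c^+$. This set is existential by induction, and $\hat p$ witnesses that it contains $c_0$. If $h^+\to\infty$ along a sequence in $Z_1$, then $t^+\to0$. Applying $\pi$ and \eqref{backtoZ}, we see that $\lim Z_1\subseteq\lim Z$.

Now suppose that $1/t$ lies in the convex hull of $M$. Then $\st:K\to M$ is a $T$-embedding which commutes with $\log$, so $p^+$ and $\st p^+$ have the same $T_e$-type. By cell decomposition, the model of $T_e$ generated by $p^+$ lies in the convex hull of $M$. Extend it to a section $L$, and let $c_1$ be the tuple from $L$ with standard part $c_0$. The point $p$ witnesses that $c_1\in\lim(D_2)_{p^+}$ holds in $L$. Hence $c_0\in\lim(D_2)_{\st p^+}$ holds in $M$. By continuity, $\st p^+$ satisfies $w_i^+=y_i(a_i^+)$. Thus, $c_0$ lies in
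\[
\big\{c:c\in\lim(D_2)_{q^+}\text{ for some }q^+\text{ with }w_i^+=y_i(a_i^+)\text{ for all }i\big\}.
\]
This set is existential, and it is contained in $\lim Z$ by \eqref{backtoZ}.
\end{proof}

\subsection{The main theorem and its consequences}
We use the following combination of theorems of Lion and Wilkie.

\begin{fact}[\cite{Li02,Wi99}]\label{complement}
For each $n$, let $\mathcal F_n$ be an algebra of $\mathcal C^\infty$-functions on $\R^n$ containing the affine functions. Suppose that this family is closed under partial derivatives, affine substitutions, and reciprocals of nowhere vanishing functions. Suppose also that every map in $\mathcal F_n^n$ has only finitely many nonsingular zeros. Then the fibers of each map in $\mathcal F_n^m$ have a uniformly bounded number of connected components. Consequently, the sets obtained from zero sets of functions in the family by finite unions, intersections, projections and topological closures form an o-minimal structure.
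\end{fact}

\begin{proof}[Proof of Theorem~\ref{main}]
Part (1) was proved in \S\ref{sec:sum}. Let $\mathcal F_n$ consist of the $\mathcal C^\infty$-functions on $\R^n$ all of whose partial derivatives, including that of order $0$, have existential graphs. The existential sets are exactly the projections of zero sets of such functions. To see this, use the model completeness of $T_e$, and parametrize half-lines and $[-1,1]$ by $c+x^2$ and $2x/(1+x^2)$.

For $F\in\mathcal F_n^n$, consider the set of pairs $(q,1/\det\Jac_F(q))$, where $q$ is a nonsingular zero of $F$. It is closed, discrete and existential. If it were infinite, then it would be unbounded. Proposition~\ref{curves}(1) would then give a tuple of germs in $\D$, tending to infinity, whose values eventually lie in this discrete set. This is impossible, so Fact~\ref{complement} applies. By Proposition~\ref{curves}(2), applied to products $\R\times Z$, the closure of an existential set is existential. Hence the existential sets form an o-minimal structure. This proves (2).

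For (3), let $\psi:\R\to\R$ be definable in $\R_\D$. Its graph is existential, so Proposition~\ref{curves}(1) gives $f,g\in\D$ with $g>\R$ and $\psi\circ g=f$. The germ of $\psi$ is $f\circ g\inv\in\D$.
\end{proof}

\begin{corollary}
Every finite system of algebraic differential equations and inequalities over $H(\R_\D)$ which has a solution in some Hardy field extension has a solution definable in $\R_\D$. The field $H(\R_\D)$ has no proper differentially algebraic Hardy field extension, and it is isomorphic to an elementary differential subfield of $\T$.
\end{corollary}
\begin{proof}
Combine Theorem~\ref{main}(3) with the results of~\cite[Chapter 16]{ADH17} on $H$-closed fields.
\end{proof}

\begin{corollary}
Let $A:(\R^{1+n},0)\to\R^n$ be an analytic germ, and let $\hat y\in t\R[[t]]^n$ be a formal solution of $t^ky'=A(t,y)$. Then this equation has a solution on some interval $(0,\epsilon)$ which is definable in $\R_\D$ and has asymptotic expansion $\hat y$.
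\end{corollary}
\begin{proof}
The entries of $\hat y(1/x)$ lie in $\D$. Apply $s$.
\end{proof}

\begin{remark}
The structure $\R_\D$ is exponentially bounded, so $H(\R_\D)$ is not a maximal Hardy field. Our results leave open the question, raised in~\cite{MM17}, of whether a maximal Hardy field can come from an o-minimal structure.
\end{remark}

\appendix
\section{Differential equations on a tilted half-plane}\label{sec:app}

In this appendix, we prove Proposition~\ref{solve}. Put $\mu:=\mu_{j+1}$ and $\nu:=\mu_j$, and let primes on transseries denote $d/d\mu$. Since $\mu\in\E_j$, we have $w=O(e^{C\phi})$. Take $Y$ and $\Lambda$ as in (E3). Let $N$ be large, and let $y_*$, $Y_*$ and $L_b$ be approximants of $\sigma y$, $\sigma Y$ and $\sigma\lambda_b$ with errors $O(e^{-3N\phi})$. The substitution
\[
F\ =\ y_*+e^{-N\phi}Y_*u
\]
turns the equation $dF/dw=P(F)$ into
\begin{equation}\label{reduced}
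\frac{du_b}{dz}\ =\ a_bu_b+g_b(z,u),\qquad a_b\ :=\ \frac{d}{dz}(L_b+N\phi).
\end{equation}
By Remark~\ref{tube}, $g$ is holomorphic and $O(e^{(C-N)\phi})$ for $|u|\leq2$. Here and below, the constants $C$ in exponents do not depend on $N$.

Let $X$ be the Banach algebra of bounded continuous functions on $\re z\geq\rho$ which are holomorphic in the interior, where $\rho$ is large. By the maximum principle, $I:=e^{-cz}X$ is a closed ideal.

\begin{lemma}\label{paths}
Suppose that $\lambda_b\preceq\mu$. There is a linear map $J_b:e^{-C\phi}X\to X$ such that $J_bg$ is the unique solution in $X$ of $du/dz=a_bu+g$. We have $\|J_bg\|\leq\|e^{C\phi}g\|$ and $J_b(e^{-C\phi}I)\subseteq I$.
\end{lemma}
\begin{proof}
We give paths $\zeta(t)$ from $z$ to infinity, depending holomorphically on $z$, along which $\re\zeta$ does not decrease and
\begin{equation}\label{progressive}
\re(a_b\dot\zeta)\ \geq\ |e^{-C\phi}\dot\zeta|,\qquad\re\int_z^{\zeta(t)}a_b\ \to\ +\infty.
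\end{equation}
The lemma then holds with $J_bg(z):=-\int_z^\infty\exp(-\int_z^\zeta a_b)g(\zeta)\,d\zeta$.

Suppose that $\lambda_b\preceq\nu$. Then $a_b=N\sigma(\nu')(1+O(1/N)+o(1))$. The transseries $\mu\nu''/\nu'$ has a limit $p\in[-1,0]$, so $\arg\sigma(\nu')=p\arg z+o(1)$. Take $\zeta(t):=(\sqrt z+t)^2$, so $\arg\dot\zeta=\frac12\arg\zeta$. For large $N$ and $\rho$, we get $|\arg(a_b\dot\zeta)|\leq\pi/3$, and \eqref{progressive} follows.

Otherwise $\lambda_b\asymp\mu$. We have
\[
a_b\ =\ (L_b'+N\phi')\big(1+i\theta+o(\theta)\big).
\]
The first factor is slow, it has a nonzero limit $a_\infty$, and its imaginary part differs from $\beta:=\sigma(\im\lambda_b')(|w|)$ by a negligible function. By Lemma~\ref{dichotomy}, either $\theta=o(\beta)$ and $\im a_b\sim\beta$, or $\beta$ is negligible, $a_\infty$ is real and $\im a_b\sim a_\infty\theta$. In both cases, $\im a_b$ has constant sign and $\theta=O(\im a_b)$. One of the vertical rays $z\pm it$ satisfies \eqref{progressive}.
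\end{proof}

If $\lambda_b\succ\mu$, then $a_b\to\infty$. Here we use that differentiation is bounded modulo $I$. Put
\[
Du(z)\ :=\ \frac1{2\pi i}\int_{\rho+i\infty}^{\rho-i\infty}\Big(\frac{1-e^{-c(z-\zeta)}}{z-\zeta}\Big)^2u(\zeta)\,d\zeta.
\]
The kernel is bounded by $\min(c^2,4|z-\zeta|^{-2})$, so $D$ is an operator on $X$ of norm at most $2c$. Expanding the square and using Cauchy's formula, we get $Du-du/dz=O(e^{-cz})$ for $\re z\geq\rho+1$. In particular, $D(I)\subseteq I$.

\begin{proof}[Proof of Proposition~\ref{solve}]
On the unit ball of $X^d$, where $d$ is the length of $y$, define
\[
(\mathcal Tu)_b\ :=\
\begin{cases}
J_b\big(g_b(z,u)\big)&\text{if }\lambda_b\preceq\mu,\\
a_b^{-1}\big(Du_b-g_b(z,u)\big)&\text{if }\lambda_b\succ\mu.
\end{cases}
\]
For large $N$ and then large $\rho$, this is a contraction of the ball, and it preserves congruence modulo $I$. Its fixed point $u^*$ gives a $(c,N-C)$-solution. As $N$ is arbitrary, this proves existence.

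For uniqueness, fix a large $N$. Let $F$ be a $(c,3N)$-solution, and let $u$ be the corresponding tuple. For large $\rho$, both $u$ and $du/dz$ lie in the unit ball. The error $E$ in \eqref{reduced} lies in $e^{-cz}\cN$ and is $O(e^{-C\phi})$, with $C$ as in Lemma~\ref{paths}. The function $e^{cz+C\phi}E$ is bounded on a vertical line and has growth $e^{o(|z|)}$, so it is bounded on the half-plane. Thus, $E$ has entries in $e^{-C\phi}I$, and $u\equiv\mathcal Tu$ modulo $I$. Iterating and using that $I$ is closed, we get $u\equiv u^*$. Any two $(c,3N)$-solutions can be compared in this way on a common half-plane.

If $j=r$, then every $\lambda_b$ satisfies $\lambda_b\preceq\nu$. The operator $D$ is not used, and the fixed points of $\mathcal T$ are exactly the solutions of \eqref{reduced} in the unit ball.
\end{proof}

\end{document}
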